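\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
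\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Strichartz estimates with transport noise]
{Strichartz estimates with arbitrarily small loss and the nonlinear Schr\"odinger
equation with transport noise on a compact riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a transport noise of Kraichnan type, of arbitrarily small intensity,
reduces the loss in the Strichartz estimates to $\eps$ derivatives on every compact
riemannian manifold of dimension $d\ge2$. This holds for all admissible pairs $(p,q)$ with
$p\ge 2(d+1)/d$. Without noise these estimates are false on spheres.
We deduce that the defocusing nonlinear Schr\"odinger equation driven by this noise has a
unique global solution for every initial datum of finite energy, on every compact manifold
of dimension $d\ge 3$ and for every energy-subcritical power.
The proof rests on a stochastic Strichartz inequality in Schatten classes.
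\end{abstract}

\maketitle

\section{Introduction}

This paper has two goals. One is to show that a conservative noise can remove the loss of
derivatives from the Strichartz estimates on an arbitrary compact manifold, up to an
$\eps$. The other is to solve, in the presence of this noise, the energy-subcritical Cauchy
problem on every compact manifold and in every dimension.

Let $(M,g)$ be a compact connected riemannian manifold without boundary, of dimension
$d\ge2$. A pair $(p,q)$ with $p>2$ is admissible if $\frac2p+\frac dq=\frac d2$. For such pairs
Burq, G\'erard and Tzvetkov \cite{BGT04} proved that
\begin{equation}\label{eq:BGT}
\|e^{it\Delta}f\|_{L^p(0,1;L^q)}\le C\|f\|_{H^{1/p}} .
\end{equation}
Some loss is unavoidable: on the sphere, the harmonics $(x_1+ix_2)^n$ show that at least
$\frac{d-1}2(\frac12-\frac1q)$ derivatives are needed. We study the equation
\begin{equation}\label{eq:NLS}
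du=\big(i\Delta u-i|u|^\alpha u\big)\,dt+\sum_\lambda \xi_\lambda\cdot\nabla u\circ dW_\lambda,
\qquad u(0)=u_0 .
\end{equation}
The $W_\lambda$ are independent real Brownian motions. The $\xi_\lambda$ are divergence free
vector fields which excite all scales and whose sum is barely Lipschitz in mean square; see
Assumption \ref{ass:noise}. Such a noise exists on every $M$, it preserves the mass, and its
intensity can be as small as we wish. Our first result, Theorem \ref{thm:strichartz}, says
that the solution of the linear equation with initial datum $f$ satisfies
\begin{equation}\label{eq:main}
\E\|u\|_{L^p(0,1;L^q)}\le C_\eps\|f\|_{H^\eps}\qquad\text{for every }\eps>0,
\end{equation}
for all admissible pairs with $p\ge 2(d+1)/d$. Our second result, Theorem \ref{thm:global},
says that for every $d\ge3$, every $0<\alpha<\frac4{d-2}$ and every $u_0\in H^1(M)$, equation
\eqref{eq:NLS} has a unique global solution, with probability one. This is the full range of
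powers of the euclidean theorem of Ginibre and Velo \cite{GV}.

We now recall the earlier work. Improvements of \eqref{eq:BGT} have relied on the geometry.
On flat tori the loss is arbitrarily small for $p=q$, by Bourgain and Demeter \cite{BD}. In
nonpositive curvature a logarithm can be gained, by Huang and Sogge \cite{HS}. On a general
manifold, \cite{BGT04} gives unique global solutions of finite energy for all powers when
$d=2$, but only for $\alpha\le2$ when $d=3$. The subquintic range is known on special
three-manifolds such as $S^3$ and $S^2\times S^1$ \cite{BGT05}. On the other hand,
concentrating harmonics make the flow on spheres unstable above the scaling regularity
\cite{BGT02}. The stochastic theory, begun on $\mathbb R^d$ by de Bouard and Debussche
\cite{dBD}, has inherited these restrictions. Brze\'zniak and Millet \cite{BM} transferred
\eqref{eq:BGT} to stochastic convolutions and obtained global solutions for $d=2$, leaving
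$d=3$ open. Their paper is our starting point. Brze\'zniak, Hornung and Weis constructed
martingale solutions for all subcritical powers \cite{BHW19} and proved uniqueness for $d=3$,
$\alpha\le2$ \cite{BHW22}. In these works the noise is a potential and is treated as a
perturbation. We know of no published uniqueness result, with or without a conservative
noise, that covers all subcritical powers on an arbitrary manifold in any dimension $d\ge3$.
Regularizing effects of other kinds are known for white noise dispersion \cite{DT} and for
superlinear non-conservative noise \cite{BFMZ}.

The paper is organised as follows. Section \ref{sec:linear} introduces the noise and the
linear flow. Section \ref{sec:str} contains the proof of \eqref{eq:main}, which goes as
follows. After a time $t$, a wave of frequency $N$ has been scattered by the modes of the
noise of frequency $K\approx N\sqrt t$. It is therefore a stochastic integral with respect to
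these modes. The covariance of this integral is small in a Schatten class, and this smallness
survives any later unitary evolution, whatever the geodesic flow does. A Strichartz estimate
for orthonormal systems, needed only for times of order $1/N$, turns it into a bound on the
Strichartz norm by its own square root. The remaining $\eps$ loss prevents a fixed point
argument in high dimension. In Section \ref{sec:stab} we prove instead a stability estimate in
$L^2$ by means of a normal form. Section \ref{sec:global} gives the a priori bounds and the
global solution.

Several of our tools come from elsewhere. The treatment of stochastic convolutions follows
\cite{BM}. Strichartz estimates for orthonormal systems and their proof by duality are due to
Frank, Lewin, Lieb and Seiringer \cite{FLLS} and to Frank and Sabin \cite{FS}; see \cite{WZZ}
for compact manifolds. Dispersive estimates are derived from phase space localization in
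\cite{KTa}. The dissipation hidden in a transport noise is exploited in \cite{Gal,FL}. That
noise gives access to averaged quantum dynamics beyond the Ehrenfest time is the theme of
\cite{HRR,GZ}. We also use the argument of Christ and Kiselev \cite{CK}, normal forms
\cite{Sh}, and the combination of lossy Strichartz estimates with energy estimates \cite{KTz}.

Our results concern transport noise only. They say nothing about the deterministic equation or
about the potential noise of \cite{BM}. We leave open the pairs with $p<2(d+1)/d$ and the
critical power $\alpha=\frac4{d-2}$. For $d\ge4$ we only prove that the paths are weakly
continuous in $H^1$, as in \cite{BHW19,BHW22}.

\smallskip
\textbf{Notation.} The norm and the scalar product of $L^2=L^2(M)$ are $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$, and $H^{s,q}=(1-\Delta)^{-s/2}L^q$. The Schatten classes are
$\fS^a$. We fix a real orthonormal basis $(e_j)$ of eigenfunctions. By frequencies we mean
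eigenvalues of $\sqrt{-\Delta}$. The projection $\Pi_N$ onto the frequencies at most $N$ has
rank $O(N^d)$. We write $h=1/N$ and $\|f\|_{H^n_h}=\|(1-h^2\Delta)^{n/2}f\|$. A quantity is
\emph{negligible} if it is $O(N^{-k})$ for every $k$.

Fix $\varphi\in C_0^\infty((-4,4);[0,1])$ equal to $1$ on $[-1,1]$. Put
$S_N=\varphi(N^{-2}\Delta)$, $P_1=S_1$ and $P_N=S_N-S_{N/2}$ for $N=2,4,\dots$. We use
Bernstein's inequalities and the following bounds from \cite[Proposition 2.1 and Lemma
2.5]{BGT04}:
\begin{gather}
|\nabla_x^jS_N(x,y)|\le C_{j,k}N^{d+j}\big(1+N\dist(x,y)\big)^{-k},\label{eq:kernel}\\
\|e^{it\Delta}S_N\|_{L^1\to L^\infty}\le C|t|^{-d/2}\qquad\text{for }|t|\le c/N.\label{eq:disp0}
\end{gather}
The $W_\lambda$ are Brownian motions for a filtration $(\cF_t)$ satisfying the usual
conditions. All forcing terms are progressively measurable. Constants do not depend on $N$
unless we say so.

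\section{The linear equation}\label{sec:linear}

\subsection{The noise}

\begin{assumption}\label{ass:noise}
For each \emph{level} $K=1,2,4,\dots$ we are given a number $\nu_K>0$ and at most $CK^d$
smooth real divergence free vector fields $\sigma_{K,l}$. With constants independent of $K$:
\begin{itemize}
\item[(i)] $\sum_l|\nabla^j\sigma_{K,l}(x)|^2\le C_jK^{2j}$ for all $j\ge0$ and $x\in M$;
\item[(ii)] $\sum_l|\sigma_{K,l}(x)\cdot\zeta|^2\ge c|\zeta|^2$ for all $x\in M$ and $\zeta\in T_xM$;
\item[(iii)] $\|\sum_lc_l\sigma_{K,l}\|^2\le CK^{-d}\sum_l|c_l|^2$ for all scalars $c_l$;
\item[(iv)] $\sum_KK^2\nu_K<\infty$, and $\nu_K\ge c_\delta K^{-2-\delta}$ for every $\delta>0$.
\end{itemize}
For $\lambda=(K,l)$ we put $\xi_\lambda=\sqrt{\nu_K}\,\sigma_{K,l}$ and
$A_\lambda=\xi_\lambda\cdot\nabla$.
\end{assumption}

This assumption is in force throughout the paper.

\begin{remark}
One may take $\nu_K=\nu K^{-2}(\log 2K)^{-2}$ with any $\nu>0$. To construct the fields, cover
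$M$ by coordinate balls of radius $c/K$ whose doubles have bounded overlap. For a ball with
centre $x_0$ and an index $i\le d$, choose $j\ne i$ and put
\[
\psi=(x^j-x_0^j)\,\chi\big(K(x-x_0)\big),\qquad
\sigma=(\det g)^{-1/2}\big(\partial_j\psi\,\partial_i-\partial_i\psi\,\partial_j\big),
\]
where the cutoff equals $1$ on the ball and is supported in its double. Then $\dv\sigma=0$ and
$\sigma=(\det g)^{-1/2}\partial_i$ on the ball, so (i)--(iii) hold. On a torus one may also take
the divergence free Fourier modes with $|k|\approx K$, multiplied by $K^{-d/2}$. This is
Kraichnan's model \cite{Kr}.
\end{remark}

The operators $A_\lambda$ are real and skew-symmetric. The expression $A_\lambda u\circ
dW_\lambda$ always stands for $A_\lambda u\,dW_\lambda+\frac12A_\lambda^2u\,dt$. Suppose that
$\lambda$ runs over some levels $K\ge L$. Then $\cA=\frac12\sum A_\lambda^2$ has the form
$\dv(a\nabla\cdot)$ with $|a|\le CL^{-2}$ and $|\nabla a|\le CL^{-1}$. Also $A_\lambda
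w=\dv(w\xi_\lambda)$ and $\sum|\xi_\lambda|^2\le CL^{-2}$. Hence, for $N\ge L$ and
$s\in\{0,1\}$,
\begin{equation}\label{eq:high}
\|\Pi_N\cA w\|\le C\frac{N^{2-s}}{L^2}\|w\|_{H^s},\qquad
\Big(\sum_\lambda\|\Pi_NA_\lambda w\|^2\Big)^{1/2}\le C\frac{N^{1-s}}{L}\|w\|_{H^s}.
\end{equation}
Put $C_\lambda=[-\Delta,A_\lambda]$ and $C'_\lambda=[C_\lambda,A_\lambda]$. Since
$\dv\xi_\lambda=0$, we have
\begin{equation}\label{eq:C}
C_\lambda=\dv(c_\lambda\nabla\cdot),\quad C_\lambda'=\dv(c'_\lambda\nabla\cdot),\qquad
\sum_\lambda|c_\lambda(x)|^2+\sum_\lambda|c'_\lambda(x)|\le C\sum_KK^2\nu_K .
\end{equation}
Indeed, up to sign, $c_\lambda$ and $c_\lambda'$ are the first and second Lie derivatives of
$g^{-1}$ along $\xi_\lambda$.

\subsection{Solutions of finite energy}
We consider, in $H^{-1}$, the equation
\begin{equation}\label{eq:lin}
du=(i\Delta u+G)\,dt+\sum_\lambda A_\lambda u\circ dW_\lambda .
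\end{equation}
In this section $\lambda$ may run over any set of levels.

\begin{lemma}\label{lem:H1}
{\rm(i)} Let $u$ solve \eqref{eq:lin} with $u(0)\in H^1$. Suppose that, almost surely, $u\in
L^2(0,T;H^1)$ and $G\in L^2(0,T;H^{-1})$. Then $u$ is continuous in $L^2$ and
$d\|u\|^2=2\Re\langle G,u\rangle dt$. If also $G\in L^1(0,T;H^1)$, then $u$ is continuous in
$H^1$ and
\begin{equation}\label{eq:H1}
d\|\nabla u\|^2=2\Re\langle\nabla G,\nabla u\rangle dt+\sum_\lambda\langle C_\lambda u,u\rangle dW_\lambda
+\frac12\sum_\lambda\langle C'_\lambda u,u\rangle dt.
\end{equation}
{\rm(ii)} For $f\in H^1$ and $G\in L^2(\Omega\times[0,T];H^1)$ there is a unique such solution
with $u(0)=f$, and
$\E\sup_{[0,T]}\|u\|^2_{H^1}\le C_T\big(\|f\|_{H^1}^2+\E\int_0^T\|G\|_{H^1}^2dt\big)$.
\end{lemma}

\begin{proof}
The first identity is the It\^o formula of \cite{KR}. For the second, let
$R=(1-\eta\Delta)^{-1}$ and $Y=-\Delta R$, and apply It\^o's formula to $\langle Yu,u\rangle$.
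The noise contributes through
\[
[Y,A_\lambda]=RC_\lambda R,\qquad
[[Y,A_\lambda],A_\lambda]=RC'_\lambda R-2\eta\,RC_\lambda RC_\lambda R .
\]
As $\eta\to0$, $R$ tends strongly to the identity on $H^1$. The operators $\eta R:H^{-1}\to
H^1$ are uniformly bounded and tend strongly to $0$. By \eqref{eq:C} and dominated convergence
we obtain \eqref{eq:H1}. Thus $\|\nabla u\|$ is continuous, and so $u$ is continuous in $H^1$.

For (ii), add $\mu\Delta u\,dt$ with $\mu>0$. The equation becomes coercive and is solved in
\cite{KR}. The new term makes a nonpositive contribution in the computation above. The
Burkholder and Gronwall inequalities then give the bound uniformly in $\mu$, and a weak limit
as $\mu\to0$ solves \eqref{eq:lin}. Uniqueness follows from (i).
\end{proof}

When $G=0$ the solution map preserves the $L^2$ norm, so it extends to data in $L^2$.

\subsection{Flows with finitely many levels}
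Let $1\le L\le N$. We write $B\in\cD_L$ if, in a fixed finite atlas, $B=\sum_{|\beta|\le
n}b_\beta(h\partial)^\beta$ with $|\partial^\gamma b_\beta|\le C_\gamma L^{|\gamma|}$. Here $n$
and the $C_\gamma$ are independent of all parameters. Such a $B$ is uniformly bounded from
$H^{k+n}_h$ to $H_h^k$. We also allow families indexed by $l$, in which case $|\cdot|$ is the
$\ell^2$ norm in $l$. A product of two families is summed over $l$. The Leibniz rule and the
Cauchy--Schwarz inequality give
\begin{equation}\label{eq:calc}
\cD_L\cD_L\subset\cD_L,\qquad[\cD_L,\cD_L]\subset hL\,\cD_L,\qquad
(A_{K,l})_l\in\sqrt{\nu_K}\,N\,\cD_K\quad(K\le N).
\end{equation}

Let $u$ be a smooth solution of \eqref{eq:lin} with $G=0$. Let
$Y=Y(t)=e^{it\Delta}Y_0e^{-it\Delta}$, where $Y_0$ has finite order on the Sobolev scale. We
have $YA^2=A^2Y+2A[Y,A]+[[Y,A],A]$. Hence It\^o's formula and skew-symmetry give
\begin{equation}\label{eq:Y}
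\frac d{dt}\E\|Yu\|^2=\sum_\lambda\E\Big(\|[Y,A_\lambda]u\|^2
+\Re\big\langle[[Y,A_\lambda],A_\lambda]u,Yu\big\rangle\Big).
\end{equation}

\begin{lemma}\label{lem:flow}
Let $\lambda$ run over a set $\cK$ of levels at most $N$. There is an adapted process of unitary
operators $V(t)$ such that $V(t)f$ solves \eqref{eq:lin} with $G=0$ and initial datum $f$.
Uniformly in $t\le1$ and in $\cK$,
\begin{equation}\label{eq:Hn}
\E\|V(t)f\|_{H^n_h}^2+\E\|V(t)^*f\|_{H^n_h}^2\le C_n\|f\|^2_{H^n_h}\qquad(n\ge0).
\end{equation}
Moreover, for all $\delta>0$ and $m,n<\infty$, the operator
$(1-\Delta)^n(1-\Pi_{N^{1+\delta}})V(t)\Pi_N$ is negligible in $L^m(\Omega;\fS^2)$. The same
holds with $V(t)^*$ in place of $V(t)$.
\end{lemma}

\begin{proof}
Take $Y=(1-h^2\Delta)^k$. By \eqref{eq:calc}, at level $K$ the first and second commutators in
\eqref{eq:Y} lie in $\sqrt{\nu_K}K\cD_K$ and $\nu_KK^2\cD_K$. Both have order $2k$. So the right
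side of \eqref{eq:Y} is at most $C_k\E\|Yu\|^2$. The same bound shows that the viscous equation
is coercive in $H_h^{2k}$, with estimates uniform in the viscosity. Hence smooth data give
smooth solutions, and these satisfy the first half of \eqref{eq:Hn}. By Lemma
\ref{lem:H1}(i), the solutions starting from the $e_j$ remain orthonormal. They define
isometries $V(t)$.

Let $V'$ be the flow with $-\Delta$ in place of $\Delta$. For smooth $f$, the smoothing operator
$\gamma(t)=\E\,\langle\cdot,V(t)f\rangle V(t)f$ solves
$\dot\gamma=[i\Delta,\gamma]+\frac12\sum[A_\lambda,[A_\lambda,\gamma]]$. The operator $\gamma'$
built from $V'$ and a smooth $f'$ solves the adjoint equation. Thus
$\operatorname{tr}\gamma(s)\gamma'(t-s)$ does not depend on $s$, that is,
$\E|\langle V(t)f,f'\rangle|^2=\E|\langle f,V'(t)f'\rangle|^2$. Summing over $f=e_j$ with
weights, we get
\[
\E\|V(t)^*f'\|_{H^n_h}^2=\E\|V'(t)f'\|_{H^n_h}^2 .
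\]
This proves \eqref{eq:Hn}. For $n=0$ it shows that the contraction $V(t)^*$ is almost surely an
isometry. This holds for all $t$ at once, because $V^*f'$ is continuous:
\begin{equation}\label{eq:adj}
d(V^*f')=V^*\Big(-i\Delta+\frac12\sum A_\lambda^2\Big)f'\,dt-\sum V^*A_\lambda f'\,dW_\lambda .
\end{equation}

Finally, let $e_j$ have frequency at most $N$. Interpolating \eqref{eq:Hn} with $\|V(t)e_j\|=1$,
we see that $V(t)e_j$ is bounded in $L^m(\Omega;H^k_h)$ for all $m$ and $k$. So is $V(t)^*e_j$.
The last assertion follows by taking $k$ large and summing over these $O(N^d)$ vectors.
\end{proof}

We call $V$ the flow with levels $\cK$, and we put $V(t,s)=V(t)V(s)^*$. If $s$ is a bounded
stopping time, uniqueness shows that $V(s+\cdot,s)$ is the flow driven by the increments after
$s$. It is independent of $\cF_s$ and has the law of $V$.

Let $w$ solve \eqref{eq:lin}, as in Lemma \ref{lem:H1}(i), for a larger set of levels. Denote by
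$\sum'$ the sum over the additional levels and put $\cA=\frac12\sum'A_\lambda^2$. Then, in the
sense of distributions,
\begin{equation}\label{eq:duh}
w(t)=V(t)w(0)+\int_0^tV(t,s)\big(G+\cA w\big)\,ds+{\sum_\lambda}'\int_0^tV(t,s)A_\lambda w\,dW_\lambda(s).
\end{equation}
The stochastic integrals are taken in the filtration enlarged by the whole paths of the Brownian
motions with levels in $\cK$. To prove \eqref{eq:duh}, apply It\^o's formula to $\langle
w,Ve_j\rangle$. The terms containing $\Delta$ or the levels in $\cK$ cancel. Then replace $e_j$
by $V(t)^*\phi$, for a test function $\phi$. This is allowed because $V(t)^*\phi$ is smooth by
\eqref{eq:Hn}, and is known at time $0$ in the enlarged filtration.

\section{Stochastic Strichartz estimates}\label{sec:str}

\subsection{Convolutions with the flow}
Let $2\le p,q<\infty$ and $\cX_T=L^p(\Omega\times[0,T];L^q)$. Let $B$ be an operator from a
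Hilbert space with orthonormal basis $(\eps_j)$ into $L^2$. We write $\|B\|_{L^q}$ for the $L^q$
norm of $(\sum_j|B\eps_j|^2)^{1/2}$, which does not depend on the basis. The norm of $\cX_T$ is
extended to operator-valued processes accordingly. A family $\Phi=(\Phi_\lambda)$ of operators is
regarded as the single operator $(y_\lambda)\mapsto\sum\Phi_\lambda y_\lambda$ on the direct sum.
We use the following form of the Burkholder inequality \cite{NVW}. For processes $\Phi_\lambda$
with values in $L^q(M;\ell^2)$,
\begin{equation}\label{eq:BDG}
\E\Big\|\sum_\lambda\int_0^T\Phi_\lambda\,dW_\lambda\Big\|_{L^q}^p\le
C\,\E\Big\|\Big(\int_0^T\sum_\lambda|\Phi_\lambda|_{\ell^2}^2\,ds\Big)^{1/2}\Big\|_{L^q}^p .
\end{equation}

For $a=2$ the next lemma is the argument of \cite{BM}. We shall also need it for $a>2$.

\begin{lemma}\label{lem:conv}
Let $R(t,s)=EV(t,s)E'$, where $E$ and $E'$ are functions of $\Delta$ and $E$ has finite rank.
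Let $2\le a<\infty$. Suppose that $\|R(\cdot,0)B\|_{\cX_T}\le C_0\|B\|_{\fS^a}$ for all
deterministic $B$. Then
\begin{align*}
\Big\|\int_0^tR(t,s)B(s)\,ds\Big\|_{\cX_T}&\le C_0\int_0^T\|B(s)\|_{L^p(\Omega;\fS^a)}\,ds,\\
\Big\|{\sum_\lambda}'\int_0^tR(t,s)\Phi_\lambda(s)\,dW_\lambda\Big\|_{\cX_T}&\le
CC_0\Big(\int_0^T\|\Phi(s)\|^2_{L^p(\Omega;\fS^a)}\,ds\Big)^{1/2}.
\end{align*}
When $a=2$ it is enough to check the hypothesis for single functions.
\end{lemma}

\begin{proof}
Conditioning on $\cF_s$ gives $\|1_{t>s}R(t,s)B(s)\|_{\cX_T}\le C_0\|B(s)\|_{L^p(\Omega;\fS^a)}$.
The first bound follows by Minkowski's inequality. For the second, apply \eqref{eq:BDG} for each
$t$, and then Minkowski's inequality in $L^{p/2}(\Omega\times[0,T];L^{q/2})$. The square of the
left side is then at most $C\int_0^T\|1_{t>s}R(t,s)\Phi(s)\|_{\cX_T}^2ds$, and we conclude as
before. The last assertion is again Minkowski's inequality.
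\end{proof}

An estimate which holds only in expectation cannot be dualised path by path. For adapted
forcing terms the dual estimate holds nevertheless.

\begin{lemma}\label{lem:CK}
Let $p>2$ and let $Q$ be a real function of $\Delta$ of finite rank. Suppose that
$\|QV(\cdot)f\|_{\cX_1}\le C_0\|f\|$ for all $f$. If $\|G\|_{L^{p'}(0,1;L^{q'})}\le1$ almost
surely, then $w(t)=\int_0^tV(t,s)QG(s)\,ds$ satisfies $\|Qw\|_{\cX_1}\le C_pC_0^2$.
\end{lemma}

\begin{proof}
Let $D$ be the supremum of $\|Qw\|_{\cX_1}$ over all such $G$. It is finite because $Q$ has
finite rank. By unitarity, $\|w(t)\|^2=2\Re\int_0^t\langle Qw,G\rangle ds$. Hence $\sup_t\|w\|$
has norm at most $(2D)^{1/2}$ in $L^p(\Omega)$. Let $\tau$ be the first time at which
$\int_0^t\|G\|^{p'}_{L^{q'}}ds=\frac12$, and $\tau=1$ if there is none. Let $w_1$ and $w_2$
correspond to $1_{t\le\tau}G$ and $1_{t>\tau}G$. Then
\[
w=1_{t\le\tau}w_1+1_{t>\tau}w_2+1_{t>\tau}V(t,\tau)w(\tau).
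\]
The first two terms have disjoint supports, and their forcing terms have norm at most
$2^{-1/p'}$. For the third we condition on $\cF_\tau$. This gives $D\le
2^{1/p-1/p'}D+C_0(2D)^{1/2}$, and $1/p<1/p'$.
\end{proof}

\subsection{A dispersive estimate for short times}
At frequency $N$, the levels $K\le N^{1/2}$ are not a small perturbation over times of order
$1/N$. We show that they leave wave packets in place, although they change their phases.

In this subsection $V$ is a flow with levels at most $N^{1/2}$, $\delta>0$ is fixed, and
$N^{-2}\le\tau\le N^{-1-\delta}$. Embed $M$ in a euclidean space with coordinates $x^a$. For
$z\in M$, let $X$ denote any of the functions $x^a-x^a(z)$, and put
$X(s)=e^{is\Delta}Xe^{-is\Delta}$. All bounds below are uniform in $\tau$, $s$ and $z$. An
operator $B$ has \emph{size} $c$ if for each $n$ there is $n'$ such that $\|Bf\|_{H^n_h}\le
C_nc\|f\|_{H_h^{n'}}$. For a family of operators we take the $\ell^2$ norm on the left.

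\begin{lemma}\label{lem:comm}
Let $|s|\le\tau$, $\ad=[X(s),\cdot\,]$ and $i,j\ge1$.
\begin{itemize}
\item[(i)] If $\chi\in\cD_{\tau^{-1/2}}$, then $\ad^j\chi$ has size $\tau^{j/2}$.
\item[(ii)] If $K\le N^{1/2}$, then $(\ad^jA_{K,l})_l$ and $\sum_l[\ad^jA_{K,l},A_{K,l}]$ have size
$\tau^{(j-1)/2}$, and $\sum_l(\ad^jA_{K,l})(\ad^iA_{K,l})$ has size $\tau^{(i+j-2)/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The $k$-fold commutator of $\Delta$ with $X$ is a differential operator of order $k$. Let $J$ be
the Taylor polynomial of $X(s)$ of degree $k$ at $s=0$. Then $J\in X+N\tau\cD_1$, and $X(s)-J$
has size $(N\tau)^{k+1}\le N^{-\delta(k+1)}$. All other factors have polynomial size. Taking $k$
large, we may therefore replace $X(s)$ by $J$.

Since $[X,\cD_L]\subset h\cD_L$, \eqref{eq:calc} gives $[J,\cD_L]\subset(h+\tau L)\cD_L$. If
$L\le\tau^{-1/2}$, then $h+\tau L\le2\sqrt\tau$. This proves (i). Next, $A=(A_{K,l})_l$ lies in
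$(N/K)\cD_K$. Therefore
\[
[J,A]\in(K^{-1}+N\tau)\cD_K\subset\cD_K,\qquad[\cD_K,A]\subset\cD_K .
\]
As $K\le\tau^{-1/2}$, each further commutator with $J$ gains $\sqrt\tau$. This proves (ii).
\end{proof}

We say that a random function $f$ is \emph{concentrated at $(s,z)$} if there is $n_0$ such that,
for all $n$, $k$ and $X$,
\[
\|f\|_{L^2(\Omega;H^n_h)}\le C_nN^{n_0},\qquad\|X(s)^kf\|_{L^2(\Omega;L^2)}\le C_kN^{n_0}\tau^{k/2}.
\]
Then, for every $\eta>0$, the function $e^{-is\Delta}f$ is negligible in $L^2(\Omega;L^2)$
outside the ball with centre $z$ and radius $N^\eta\sqrt\tau$. The first condition alone implies,
by splitting at frequency $N^{1+\eta/n}$, that
\begin{equation}\label{eq:tame}
\|X(s)^jf\|_{L^2(\Omega;H^n_h)}\le CN^\eta\|X(s)^jf\|_{L^2(\Omega;L^2)}+\text{negligible}.
\end{equation}

\begin{lemma}\label{lem:conc}
Let $f$ be deterministic and concentrated at $(s,z)$.
\begin{itemize}
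\item[(i)] If $|s|\le\tau$ and $\chi\in\cD_{\tau^{-1/2}}$, then $\chi f$ is concentrated at $(s,z)$.
\item[(ii)] If $-\tau\le s\le0$, then $V(\tau)f$ is concentrated at $(s+\tau,z)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the identity $X(s)^kB=\sum_{j=0}^k\binom kj(\ad^jB)X(s)^{k-j}$. Together with Lemma
\ref{lem:comm}(i) and \eqref{eq:tame}, it proves (i).

For (ii), put $u=V(\cdot)f$. The Sobolev bounds follow from \eqref{eq:Hn}. Let
\[
m_k=\tau^{-k/2}\sup_{t\le\tau}\|X(s+t)^ku(t)\|_{L^2(\Omega;L^2)},\qquad
m_k^*=1+N^\eta\max_{j<k}m_j .
\]
Apply \eqref{eq:Y} with $Y=X(s+t)^k$, and move all powers of $X(s+t)$ to the right by the identity
above. By Lemma \ref{lem:comm}(ii), at each level both commutators in \eqref{eq:Y} have the form
$\sum_{j\ge1}B_jX(s+t)^{k-j}$. The size of $B_j$ is $\tau^{(j-1)/2}$ for the first commutator,
and $\tau^{(j-2)/2}$ for the second one summed over $l$. There are $O(\log N)$ levels.
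Integrating over $[0,\tau]$ and using \eqref{eq:tame}, we find
\[
m_k^2\le C_kN^{2n_0}+C_k\log N\,\big((m_k^*)^2+m_k^*m_k\big).
\]
Hence $m_k\le C_k(N^{n_0}+m_k^*\log N)$. Since $\eta$ is arbitrary, induction gives $m_k\le
C_kN^{n_0+1}$ for every $k$.
\end{proof}

\begin{proposition}\label{prop:disp}
For all $\eps>0$, $m<\infty$ and $0<\tau\le N^{-1-\delta}$,
\[
\big(\E\|S_NV(\tau)S_N\|^m_{L^1\to L^\infty}\big)^{1/m}\le CN^\eps\tau^{-d/2}.
\]
\end{proposition}

\begin{proof}
For $\tau\le N^{-2}$ this is Bernstein's inequality, so let $\tau\ge N^{-2}$. Put
$\phi_y=S_N(\cdot,y)$. By \eqref{eq:kernel} it is concentrated at $(0,y)$. We must bound
$k(x,y)=\langle V(\tau)\phi_y,\phi_x\rangle$. Let $\chi_\mu\in\cD_{\tau^{-1/2}}$ be a partition
of unity subordinate to boundedly overlapping balls with centres $z_\mu$ and radius $\sqrt\tau$.
Write
\[
\phi_y=\sum_\mu f_\mu,\qquad f_\mu=e^{-i\tau\Delta}\chi_\mu e^{i\tau\Delta}\phi_y,\qquad
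g_\mu=V(\tau)f_\mu .
\]
By \eqref{eq:disp0}, $\|g_\mu\|=\|f_\mu\|\le C\tau^{-d/4}$. By construction $f_\mu$ is
concentrated at $(-\tau,z_\mu)$. By Lemma \ref{lem:conc}(i), applied to $e^{i\tau\Delta}\phi_y$,
it is also concentrated at $(0,y)$. By Lemma \ref{lem:conc}(ii), $g_\mu$ is concentrated both at
$(0,z_\mu)$ and at $(\tau,y)$.

Let $\ell=N^\eta\sqrt\tau$. The first property shows that $\langle g_\mu,\phi_x\rangle$ is
negligible unless $\dist(x,z_\mu)\le2\ell$. This leaves $O(N^{\eta d})$ indices. The second
property and \eqref{eq:disp0} show that, up to a negligible term,
\[
|\langle g_\mu,\phi_x\rangle|=|\langle e^{-i\tau\Delta}g_\mu,e^{-i\tau\Delta}\phi_x\rangle|
\le\|g_\mu\|\,\|1_{\dist(\cdot,y)\le\ell}\,e^{-i\tau\Delta}\phi_x\|\le CN^{\eta d/2}\tau^{-d/2}.
\]
The error terms are negligible in $L^2(\Omega)$ and are almost surely bounded by a power of $N$.
So they are negligible in every $L^m(\Omega)$. Thus $\|k(x,y)\|_{L^m(\Omega)}\le CN^{2\eta
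d}\tau^{-d/2}$. Finally, $\sup|k|\le CN^{2d/m}\|k\|_{L^m(M\times M)}$ by Bernstein's inequality.
We take $m$ large and $\eta$ small.
\end{proof}

\subsection{Estimates in Schatten classes for short times}
In this subsection and the next one we use the admissible pair
\begin{equation}\label{eq:pq}
p=\frac{2(d+1)}d,\quad q=\frac{2(d+1)}{d-1},\qquad\text{for which}\qquad
\frac1p=\frac14+\frac1{2q}=\frac d2\Big(1-\frac2p\Big).
\end{equation}

\begin{proposition}\label{prop:window}
Let $V$ be a flow with levels at most $N$, let $\delta,\eps>0$ and let $T=N^{-1-\delta}$. Then
$\|S_NV(\cdot)B\|_{\cX_T}\le CN^\eps\|B\|_{\fS^p}$ for every $B$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Suppose that the levels are at most $N^{1/2}$. Put
\[
D=1+\sup_{s,t\in[0,T]}|t-s|^{d/2}\|S_NV(t,s)S_N\|_{L^1\to L^\infty}.
\]
By \eqref{eq:adj} and Kolmogorov's criterion, the norm of $V^*S_N$ in
$L^m(\Omega;C^{1/4}([0,T];\fS^2))$ is at most $C_mN^{d+2}$. So, up to a term bounded in
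$L^m(\Omega)$, the supremum may be taken over a grid whose cardinality is a fixed power of $N$.
Proposition \ref{prop:disp} with $m$ large then shows that $\|D\|_{L^m(\Omega)}\le CN^\eps$ for
all $m$ and $\eps$.

Fix $\omega$ and define $\cT:L^2\to L^2([0,T]\times M)$ by $\cT f=S_NV(\cdot)f$. The operator
$\cT\cT^*$ has the kernel $S_NV(t,s)S_N$. Split it into $O(\log N)$ pieces $\Gamma_\tau$, with
$\tau=2^jN^{-2}$, according to $|t-s|\le\tau$ for $j=0$ and $\tau/2<|t-s|\le\tau$ for $j\ge1$.
The integral kernel of $\Gamma_\tau$ is bounded by $CD\tau^{-d/2}$. For functions $a_1,a_2$ on
$[0,T]\times M$, Young's inequality in time gives
\[
\|a_1\Gamma_\tau a_2\|_{\fS^2}\le CD\tau^{\frac{1-d}2}\|a_1\|_{L^4_tL^2_x}\|a_2\|_{L^4_tL^2_x},
\qquad
\|a_1\Gamma_\tau a_2\|_{\fS^\infty}\le C\tau\|a_1\|_{L^\infty}\|a_2\|_{L^\infty}.
\]
Use bilinear complex interpolation, with weight $\frac2{d+1}$ on the first bound. The powers of
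$\tau$ cancel. Summing the pieces, we get for $a\ge0$
\[
\|a\cT\|_{\fS^{2(d+1)}}^2=\|a\cT\cT^*a\|_{\fS^{d+1}}\le CD\log N\,\|a\|^2_{L_t^{2(d+1)}L_x^{d+1}}.
\]
Since $\frac1p+\frac1{2(d+1)}=\frac12$, we have
\[
\iint a^2\sum_j|\cT B\eps_j|^2\,dx\,dt=\|a\cT B\|_{\fS^2}^2\le\|a\cT\|^2_{\fS^{2(d+1)}}\|B\|_{\fS^p}^2 .
\]
By duality, $\|\cT B\|^2_{L^p(0,T;L^q)}\le CD\log N\,\|B\|^2_{\fS^p}$. This proves the claim in
this case.

\textbf{Step 2.} In general, let $V_0$ be the flow with those levels of $V$ that are at most
$N^{1/2}$. We may assume that $B$ has finite rank and smooth range. Apply \eqref{eq:duh} for
$V_0$ to $w=V(\cdot)B$, and multiply by $S_N$. Let $\Pi=\Pi_{N^{1+\eps}}$. By \eqref{eq:high}
with $L=N^{1/2}$, the operator $\Pi\cA$ has norm at most $CN^{1+2\eps}$ on $L^2$.

The map $B'\mapsto(\Pi A_\lambda B')_\lambda$ has norm at most $CN^{1/2+\eps}$ on $\fS^2$, by
\eqref{eq:high}. The same bound holds on $\fS^\infty$, as we see by taking adjoints and using
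$\sum'\|A_\lambda\Pi f\|^2\le CN^{1+2\eps}\|f\|^2$. By interpolation it holds on $\fS^p$. Also
$\|V(s)B\|_{\fS^p}=\|B\|_{\fS^p}$. So, if $\Pi$ is inserted after $V_0(t,s)$, Step 1 and Lemma
\ref{lem:conv} bound the two integrals in \eqref{eq:duh} by
\[
CN^\eps\big(TN^{1+2\eps}+T^{1/2}N^{1/2+\eps}\big)\|B\|_{\fS^p}\le CN^{3\eps}\|B\|_{\fS^p}.
\]
For the remaining parts we use Lemma \ref{lem:conv} with $R=S_NV_0(1-\Pi)(1-\Delta)$. Its
constant $C_0$ is negligible, by Lemma \ref{lem:flow} and Bernstein's inequality. The operators
$(1-\Delta)^{-1}\cA$ and $(1-\Delta)^{-1}A_\lambda$ are bounded, and the number of indices
$\lambda$ is polynomial in $N$. So these parts are negligible.
\end{proof}

\subsection{Estimates for times of order one}
From now on $0<\delta<1/100$, and $C_*$ denotes constants that depend only on $d$. We put
\[
Q=Q_N=S_{N^{1+\delta}}-S_{N^{1-\delta}/2},\qquad\Lambda=N^{1-3\delta}.
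\]
Thus $Q$ is the identity on the frequencies in $[N^{1-\delta},N^{1+\delta}]$. The next
proposition is the place where the noise helps.

\begin{proposition}\label{prop:long}
Let $V$ be the flow with all the levels at most $\Lambda$. Then, for every $f\in L^2$,
$\|QV(\cdot)f\|_{\cX_1}\le C_\delta N^{C_*\delta}\|f\|$.
\end{proposition}

\begin{proof}
We may assume that $N$ is large and $\|f\|=1$. By Lemma \ref{lem:flow} we may also assume that
$f$ has frequencies in $(N^{1-2\delta},N^{1+2\delta}]$. Put $u=V(\cdot)f$, $\tilde
N=N^{1+3\delta}$ and $S=S_{\tilde N}$. By the same lemma, $\Pi_\Lambda u$ and $(1-S)u$ are
negligible in every $L^m(\Omega;H^n)$. Since $Q=QS$, it is enough to bound the finite quantity
\[
Z=\int_0^1z(t)\,dt,\qquad z(t)=\E\|Su(t)\|_{L^q}^p .
\]
Let $T=\tilde N^{-1-\delta}$. By Proposition \ref{prop:window}, $\int_0^Tz\,dt\le CN^\delta$. Now
fix $t_1=jT\le1$ with $j\ge1$. Choose the level $K$ such that
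\[
K\le\Lambda N^{-\delta}\sqrt{t_1}<2K .
\]
Then $1\le K\le\Lambda$. By Assumption \ref{ass:noise}(iv),
\begin{equation}\label{eq:K}
\nu_K\Lambda^2t_1\ge cN^\delta,\qquad\nu_K\tilde N^2t_1\le CN^{C_*\delta},\qquad
K^{-1}t_1^{-1/2}\le CN^{C_*\delta}/j .
\end{equation}
Let $\cG$ be the $\sigma$-field generated by the Brownian motions of all the levels other than
$K$. Put $v(t)=\E[u(t)\,|\,\cG]$.

\textbf{Step 1. The conditional mean is negligible.} The process $v$ solves the equation of $u$
with the martingale terms of level $K$ removed. Their It\^o corrections remain. By Assumption
\ref{ass:noise}(ii),
\[
\frac d{dt}\|v\|^2=-\sum_l\|A_{K,l}v\|^2\le-c\nu_K\|\nabla v\|^2\le
-c\nu_K\Lambda^2\big(\|v\|^2-\|\Pi_\Lambda v\|^2\big).
\]
Hence $\E\|v(t_1)\|^2\le\exp(-cN^\delta)+\sup_{t\le1}\E\|\Pi_\Lambda u(t)\|^2$. As $\|v\|\le1$, it
follows that $v(t_1)$ is negligible in $L^p(\Omega;L^2)$.

\textbf{Step 2. The rest is a stochastic integral.} Let $\bar V(s)=\E[V(t_1,s)\,|\,\cG]$. This is
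a contraction, and it depends only on the noise before $t_1$. Let $\cG_s$ be generated by $\cG$
and by the $W_{K,l}$ up to time $s$. Then $\E[u(t_1)\,|\,\cG_s]=\bar V(s)u(s)$. With
$s_i=it_1/n$ we obtain
\[
u(t_1)-v(t_1)=\sum_{i<n}\bar V(s_{i+1})\big(u(s_{i+1})-\E[u(s_{i+1})\,|\,\cG_{s_i}]\big).
\]
By the equation and \eqref{eq:Hn}, the bracket equals
$\sum_lA_{K,l}u(s_i)(W_{K,l}(s_{i+1})-W_{K,l}(s_i))$ plus a remainder of norm $O(1/n)$ in
$L^2(\Omega;L^2)$. Here $N$ is fixed. The remainders are martingale differences, so their total
contribution is $O(n^{-1/2})$. Thus $u(t_1)-v(t_1)$ is the limit in $L^2(\Omega;L^2)$ of
\[
I_n=\sum_{i<n}\sum_l\bar V(s_{i+1})A_{K,l}u(s_i)\,\big(W_{K,l}(s_{i+1})-W_{K,l}(s_i)\big).
\]
Define $B_n$ on basis vectors by $B_n\eps_{i,l}=(t_1/n)^{1/2}\bar V(s_{i+1})A_{K,l}u(s_i)$. Put
$\cT=SV(t_1+\cdot,t_1)$, which is independent of $\cF_{t_1}$. Apply \eqref{eq:BDG} conditionally
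on $\cG$ and on the increments after $t_1$. Then apply Proposition \ref{prop:window}
conditionally on $\cF_{t_1}$. We get
\begin{equation}\label{eq:mart}
\|\cT I_n\|_{\cX_T}\le C\|\cT B_n\|_{\cX_T}\le CN^\delta\|B_n\|_{L^p(\Omega;\fS^p)}.
\end{equation}

\textbf{Step 3. The covariance is small.} For a vector field $\zeta$, consider the operator
$(c_l)\mapsto\sum_lc_l\,\sigma_{K,l}\cdot\zeta$ with values in $L^2$. By Assumption
\ref{ass:noise}(i), its $\fS^2$ norm is at most $C\|\zeta\|$. By Assumption \ref{ass:noise}(iii),
its operator norm is at most $CK^{-d/2}\|\zeta\|_{L^\infty}$. By interpolation and
\eqref{eq:pq}, its $\fS^p$ norm is at most $CK^{-1/p}\|\zeta\|_{L^p}$. Since the $\bar V(s)$ are
contractions, the triangle inequality for $B_nB_n^*$ in $L^{p/2}(\Omega;\fS^{p/2})$ gives
\[
\limsup_{n\to\infty}\|B_n\|^2_{L^p(\Omega;\fS^p)}\le
C\nu_KK^{-2/p}\int_0^{t_1}\|\nabla u(s)\|^2_{L^p(\Omega\times M)}\,ds .
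\]
By \eqref{eq:pq} and the conservation of mass, $\|Su\|_{L^p}\le\|Su\|_{L^q}^{1/2}$. So, up to a
negligible term, the integrand is at most $C\tilde N^2z(s)^{1/p}$. Moreover
$\int_0^{t_1}z^{1/p}ds\le t_1^{1-1/p}Z^{1/p}$. Therefore
\[
\limsup_{n\to\infty}\E\|B_n\|_{\fS^p}^p\le C(\nu_K\tilde N^2t_1)^{p/2}K^{-1}t_1^{-1/2}Z^{1/2}
+\text{negligible}.
\]

\textbf{Step 4. Conclusion.} Combine Step 1, \eqref{eq:mart}, Fatou's lemma, Step 3 and
\eqref{eq:K}. This gives
\[
\int_{jT}^{(j+1)T}z(t)\,dt\le CN^{C_*\delta}j^{-1}Z^{1/2}+\text{negligible}.
\]
Summing over $j\le1/T$, we obtain $Z\le CN^{C_*\delta}(1+Z^{1/2})$. Hence $Z\le CN^{2C_*\delta}$.
\end{proof}

By H\"older's inequality and the conservation of mass, Proposition \ref{prop:long} extends to
every admissible pair with $2(d+1)/d\le p<\infty$.

\subsection{Estimates for the full noise}
In the rest of the paper, $\lambda$ runs over all the levels in \eqref{eq:lin}.

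\begin{proposition}\label{prop:full}
Let $(p,q)$ be admissible with $2(d+1)/d\le p<\infty$, and let $s\in\{0,1\}$. Let $I$ be an
interval of length at most $1$ whose ends are bounded stopping times. Let $w$ have bounded paths
in $H^1$ and solve \eqref{eq:lin} on $I$, where $G=G_1+G_2$ has paths in $L^2(I;H^{-1})$. Then
\begin{multline*}
\E\|P_Nw\|_{L^p(I;L^q)}\le C_\delta N^{C_*\delta}\,\E\Big(N^{-s}\sup_I\|w\|_{H^s}
+\|Q_NG_1\|_{L^1(I;L^2)}+\|Q_NG_2\|_{L^{p'}(I;L^{q'})}\Big)\\
+C_\delta N^{-2}\,\E\|G\|_{L^1(I\times M)} .
\end{multline*}
\end{proposition}

\begin{proof}
We may assume that $N$ is large and, after a shift of time, that $I=[0,\rho]$. Use
\eqref{eq:duh} for the flow $V$ of Proposition \ref{prop:long}, with the integrands set to zero
after $\rho$. Write
\[
P_NV(t,s')=P_N\,\big(QV(t,s')Q\big)\,Q+P_NV(t,s')(1-Q^2).
\]
By Lemma \ref{lem:flow}, the last operator has negligible moments as a map from $H^{-n}$ to $L^q$,
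for every $n$. By \eqref{eq:high} with $L=\Lambda$,
\[
\|Qw\|+\|Q\cA w\|+\Big({\sum_\lambda}'\|QA_\lambda w\|^2\Big)^{1/2}\le CN^{C_*\delta-s}\|w\|_{H^s}.
\]
Also, $\cA w$ and $(A_\lambda w)_\lambda$ are bounded by $C\|w\|$ in $H^{-2}$ and in
$\ell^2(H^{-2})$. We now apply Minkowski's inequality and condition on $\cF_{s'}$. This gives the
required bound for the terms containing $w(0)$, $\cA w$, $QG_1$ and $(1-Q^2)G$.

Two terms remain: the one containing $QG_2$, and the stochastic integral. Let $\Xi(t)$ be
$\|QG_2\|_{L^{p'}(0,t;L^{q'})}$ for the first, and $N^{-s}\sup_{[0,t]}\|w\|_{H^s}$ for the second.
Suppose first that $\Xi\le\Theta$ on $I$, for a constant $\Theta$. Then the term has norm at most
$CN^{C_*\delta}\Theta$ in $\cX_1$, by Lemma \ref{lem:CK} or by Lemma \ref{lem:conv} with $a=2$.

In general, let $\tau_k=\inf\{t:\Xi(t)>2^k\}$ for $k\in\mathbb Z$, and split the integrand over
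the intervals $[\tau_k,\tau_{k+1})$. The $k$-th piece vanishes outside the event
$\{\tau_k<\rho\}\in\cF_{\tau_k}$. Condition on this event and shift time by $\tau_k$. The bounded
case shows that this piece contributes at most $CN^{C_*\delta}2^{k}\PP(\tau_k<\rho)$ to the
expected norm. Finally, $\sum_k2^k\PP(\tau_k<\rho)\le2\,\E\,\Xi(\rho)$.
\end{proof}

We can now prove our first main result.

\begin{theorem}\label{thm:strichartz}
Let $M$ be a compact riemannian manifold of dimension $d\ge2$, and let the noise satisfy
Assumption \ref{ass:noise}. Let $(p,q)$ be admissible with $2(d+1)/d\le p<\infty$. Then, for
$0\le s\le1$ and $\eps,T>0$, the solution of
\[
du=i\Delta u\,dt+\sum_\lambda\xi_\lambda\cdot\nabla u\circ dW_\lambda,\qquad u(0)=f,
\]
satisfies $\E\|u\|_{L^p(0,T;H^{s-\eps,q})}\le C\|f\|_{H^s}$.
\end{theorem}

\begin{proof}
Choose $\delta$ with $C_*\delta<\eps/2$. Proposition \ref{prop:full} and Lemma \ref{lem:H1} give
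\[
\E\|P_Nu\|_{L^p(0,T;L^q)}\le CN^{\eps/2-s}\|f\|_{H^s}
\]
for $s=1$ and, by density, for $s=0$. For $0<s<1$, apply these two bounds to $\Pi_Nf$ and to
$f-\Pi_Nf$. It remains to sum over dyadic $N$.
\end{proof}

\begin{remark}
For a given $\eps$, the lower bound in Assumption \ref{ass:noise}(iv) was used for only one
$\delta$. Thus the power law $\nu_K=\nu K^{-2-\delta}$ gives a loss of $O(\delta)$ derivatives.
\end{remark}

\section{The nonlinear equation: uniqueness and stability}\label{sec:stab}

\subsection{Preliminaries}
From now on $d\ge3$, $0<\alpha<\frac4{d-2}$ and $F(z)=|z|^\alpha z$. The map $F$ sends bounded
sets of $H^1$ to bounded sets of $H^{-1}\cap L^1$. We put
\[
r=\frac{2(d+2)}d,\qquad b=\frac{d+2}2,\qquad\text{so that}\qquad\frac1{r'}=\frac1r+\frac1b .
\]
Proposition \ref{prop:full} applies to the pair $(r,r)$. We fix $\beta$, $m$ and $m_1$ with
\[
\max\Big(\alpha,\frac4d\Big)<\beta<\frac4{d-2},\qquad r<m=\beta b<m_1<\frac{2(d+2)}{d-2}.
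\]
The letter $\sigma$ denotes any number less than $1$ such that $m_1<r(1+\frac{2\sigma}{d-2})$. All
$\sigma$ close enough to $1$ have this property.

When an interval $I$ is understood, $\|f\|_\ell$ is the norm in $L^\ell(I\times M)$, and
$\|f\|_{\theta,\ell}=\sup_NN^\theta\|P_Nf\|_\ell$. For $0<\theta<1$ we have the usual description
of this Besov norm by differences. It follows from \eqref{eq:kernel} and $S_N1=1$:
\begin{equation}\label{eq:besov}
\|f\|_{\theta,\ell}\asymp\|f\|_\ell+\sup_{0<\varrho<1}\varrho^{-\theta}
\Big(\varrho^{-d}\int_I\iint_{\dist(x,y)<\varrho}|f(t,x)-f(t,y)|^\ell\,dx\,dy\,dt\Big)^{1/\ell}.
\end{equation}
In particular, $\|f_1f_2\|_{\theta,r'}\le C\|f_1\|_{\theta,b}\|f_2\|_{\theta,r}$. Next,
$\|P_Nu\|_{L^\infty}\le CN^{d/2-1}\|u\|_{H^1}$. By H\"older's inequality and the choice of
$\sigma$, we can sum over $N$ and obtain
\begin{equation}\label{eq:GN}
\|u\|_{m_1}\le C\sup_I\|u\|_{H^1}^{1-r/m_1}\,\|u\|_{\sigma,r}^{r/m_1}.
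\end{equation}

\begin{definition}\label{def:sol}
A global solution of \eqref{eq:NLS} is an adapted process $u$ with the following properties,
almost surely. It is weakly continuous from $[0,\infty)$ to $H^1$. It belongs to
$L^r(0,T;H^{s,r})$ for all $T>0$ and $s<1$. It satisfies \eqref{eq:NLS} in $H^{-1}$.
\end{definition}

Taking $I=[0,t]$, we put
\[
|u|_t=\sup_I\|u\|_{H^1}+\|u\|_{C^{1/8}(I;L^2)}+\|u\|_{\sigma,r}.
\]
This quantity is adapted, nondecreasing and left continuous in $t$. It is finite for a solution.
Indeed, the equation gives $u\in C^{1/4}(I;H^{-1})$, and we interpolate with the bound in $H^1$.

\subsection{Stability in $L^2$}

\begin{proposition}\label{prop:stab}
Let $u$ and $v$ be adapted processes with deterministic initial values. Let $\rho\le T$ be a
stopping time. Suppose that $w=u-v$ solves \eqref{eq:lin} on $[0,\rho]$ with
$G=-i(F(u)-F(v))+H$, where $H$ has paths in $L^2(0,\rho;H^{-1})$. Suppose also that, almost
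surely,
\[
|u|_\rho+|v|_\rho\le R,\qquad\|H\|_{L^{r'}([0,\rho]\times M)}\le\eta\le1 .
\]
Then $\E\sup_{[0,\rho]}\|w\|\le C_{R,T}\big(\|w(0)\|+\eta^{1/2}\big)$.
\end{proposition}

\begin{proof}
Constants may depend on $R$. Let $I=[\tau,\tau']=[t_0\wedge\rho,(t_0+T_0)\wedge\rho]$, where
$T_0\le1$ will depend only on $R$. By iteration it suffices to prove that
\begin{equation}\label{eq:goal}
\E\sup_I\|w\|\le2\,\E\|w(\tau)\|+C\eta^{1/2}.
\end{equation}
Put $\mathsf w=\eta+\E\sup_I\|w\|$.

\textbf{Step 1. The linearized equation.} We have $F(u)-F(v)=\Gamma_1w+\Gamma_2\bar w$, where
\[
\Gamma_1=\int_0^1\partial_zF(v+sw)\,ds,\qquad\Gamma_2=\int_0^1\partial_{\bar z}F(v+sw)\,ds .
\]
We write $\Gamma=(\Gamma_1,\Gamma_2)$ and $\Gamma f=\Gamma_1f+\Gamma_2\bar f$. The function
$\Gamma_1$ is real. Since $\|w\|_r\le C$, Lemma \ref{lem:H1}(i) gives
\begin{equation}\label{eq:L2}
\|w(t)\|^2\le\|w(\tau)\|^2+2\Big|\int_\tau^t\int_M\overline{\Gamma_2}\,w^2\,dx\,ds\Big|+C\eta .
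\end{equation}
Choose $0<a<\min(\alpha,1)$ so small that $\frac a2+\frac{\alpha-a}m\le\frac1b$. Put
$\theta=a/8$ and $\gamma=\beta/\alpha-1$. We have
$|F'(z)-F'(z')|\le C|z-z'|^a(|z|+|z'|)^{\alpha-a}$. By \eqref{eq:GN}, $u$ and $v$ are bounded in
$L^m$. They are also H\"older continuous of order $1/8$ in space and in time, in the $L^2$ sense.
So H\"older's inequality and \eqref{eq:besov} give
\begin{equation}\label{eq:Gamma}
\sup_I\|\Gamma\|_{L^1}+\|\Gamma\|_{b(1+\gamma)}+\|\Gamma\|_{\theta,b}\le C,\qquad
\|\Gamma-\Gamma^L\|_b\le CL^{-\theta}.
\end{equation}
Here $\Gamma^L$ is obtained from $S_L\Gamma$ by averaging in time over each of $L$ equal
subintervals of $I$.

\textbf{Step 2. Strichartz norms of $w$.} We claim that, for $0<\kappa<\theta$,
\begin{equation}\label{eq:wstr}
\mathsf a:=\sup_NN^{-\kappa}\,\E\|P_Nw\|_r\le C_\kappa\mathsf w .
\end{equation}
Note that $\mathsf a$ is finite. Given $N$, let $\Theta=N^{\kappa/2}$, and let $N_1$ be a dyadic
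number comparable to $N^{1+\gamma/4}$. Apply Proposition \ref{prop:full} with $s=0$ and
\[
G_1=-i1_{|\Gamma|\le\Theta}\,\Gamma S_{N_1}w,\qquad
G_2=-i1_{|\Gamma|>\Theta}\,\Gamma S_{N_1}w-i\sum_{N'>N_1}\Gamma P_{N'}w+H .
\]
By \eqref{eq:Gamma}, $\|1_{|\Gamma|>\Theta}\Gamma\|_b\le C\Theta^{-\gamma}$. For a test function
$f$ we have
\[
\|(1-S_{N'/4})(\Gamma_jQ_Nf)\|_{r'}\le C(N')^{-\theta}\|\Gamma_j\|_{\theta,b}\|Q_Nf\|_{\theta,r}
\le C(N^{1+\delta}/N')^\theta\|f\|_r .
\]
Since $S_{N'/4}P_{N'}=0$, duality gives $\|Q_N\Gamma P_{N'}w\|_{r'}\le
C(N^{1+\delta}/N')^\theta\|P_{N'}w\|_r$. Also $\E\|G\|_1\le C\mathsf w$, because $b\ge2$.
Altogether,
\[
N^{-\kappa}\E\|P_Nw\|_r\le CN^{C_*\delta}\Big(N^{-\kappa/2}\mathsf w
+N^{-\gamma\kappa/4}\mathsf a+N^{-\gamma(\theta-\kappa)/4}\mathsf a\Big).
\]
Fix $\delta$ small. For large $N$ the right side is then at most $C\mathsf w+\mathsf a/2$. For
the other $N$ we use Bernstein's inequality. This proves \eqref{eq:wstr}.

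\textbf{Step 3. The high frequency part of $w^2$ oscillates in time.} For $N\ge2$ put
\[
S'_N=S_N+S_{N/2},\qquad D_N=(S_Nw)^2-(S_{N/2}w)^2=P_Nw\cdot S'_Nw .
\]
We claim that, for every smooth deterministic $\phi$,
\begin{equation}\label{eq:NF}
\E\sup_{t\in I}\Big|\int_\tau^t\int_M\phi D_N\,dx\,ds\Big|^{1/2}\le
C\|\phi\|_{C^2}^{1/2}N^{-2/(d+2)}\,\mathsf w .
\end{equation}
We may assume that $\|\phi\|_{C^2}=1$. Let $(f_1,f_2)=\int_Mf_1f_2\,dx$, without conjugation. For
this pairing $\Delta$ is symmetric and the $A_\lambda$ are antisymmetric. Put
$B=\Delta^{-1}P_N\,\phi\,S_N'$. It\^o's formula gives
\begin{align*}
d(w,Bw)={}&2i\int_M\phi D_N\,dx\,dt+i\big(w,\Delta^{-1}P_N[\phi,\Delta]S_N'w\big)dt
+\big((G,Bw)+(w,BG)\big)dt\\
&+\sum_\lambda(w,[B,A_\lambda]w)\,dW_\lambda+\frac12\sum_\lambda(w,[[B,A_\lambda],A_\lambda]w)\,dt .
\end{align*}
The operators $B$ and $\Delta^{-1}P_N[\phi,\Delta]S_N'$ have norms $O(N^{-2})$ and $O(N^{-1})$ on
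$L^2$. By H\"older's and Bernstein's inequalities, the terms containing $G$ are bounded by
\[
CN^{-2+d/b}\|\Gamma\|_{L^b}\|w\|^2+CN^{-1}\|H\|_{L^{r'}}\|w\|,\qquad\text{where }
-2+\frac db=-\frac4{d+2}.
\]

We turn to the commutators. Let $R_z=(-h^2\Delta-z)^{-1}$, with $z$ in a bounded set. Its norm
from $H_h^{-1}$ to $H_h^1$ is $O(|\operatorname{Im}z|^{-1})$, and
$[R_z,A_\lambda]=-R_zh^2C_\lambda R_z$. Hence \eqref{eq:C} and the Helffer--Sj\"ostrand formula
\cite{Zw} give, for $\psi\in C_0^\infty(\mathbb R)$,
\[
\sum_\lambda\|[\psi(h^2\Delta),A_\lambda]f\|^2_{H^1_h}\le C\|f\|^2_{H_h^{-1}} .
\]
Both $N^2\Delta^{-1}P_N$ and $S_N'$ are of the form $\psi(h^2\Delta)$, and
$[\phi,A_\lambda]=-\xi_\lambda\cdot\nabla\phi$. So
$\sum_\lambda\|[B,A_\lambda]w\|_{H_h^1}^2\le CN^{-4}\|w\|^2$, and the same holds for the
transposed operators. Also $\sum_\lambda\|A_\lambda w\|^2_{H_h^{-1}}\le CN^2\|w\|^2$. Expanding
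the outer commutator, we see that the last term is $O(N^{-1}\|w\|^2)$. The martingale has
quadratic variation at most $CN^{-4}\sup_I\|w\|^4$. We integrate in time and take square roots.
The Burkholder inequality with exponent $1/2$ then gives \eqref{eq:NF}.

\textbf{Step 4. Conclusion.} Write $w^2=(S_{N_0}w)^2+\sum_{N>N_0}D_N$. The series converges in
$L^{r/2}=L^{b'}$. The first term contributes at most $CN_0^dT_0\sup_I\|w\|^2$ to the integral in
\eqref{eq:L2}. In the term with $D_N$, split $\Gamma_2=\Gamma_2^L+(\Gamma_2-\Gamma_2^L)$ with
$L=\lceil N^c\rceil$. On each of the $L$ subintervals, $\Gamma_2^L$ is a combination of $O(L^d)$
eigenfunctions of frequency at most $2L$. By \eqref{eq:Gamma} its coefficients are $O(L^{d/2})$.
Hence \eqref{eq:NF} with $\phi=e_j$, together with \eqref{eq:Gamma} and \eqref{eq:wstr}, gives
\[
\E\sup_{t\in I}\Big|\int_\tau^t\int_M\overline{\Gamma_2}D_N\,dx\,ds\Big|^{1/2}\le
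C\big(L^{C_*}N^{-2/(d+2)}+L^{-\theta/2}N^\kappa\big)\mathsf w .
\]
Choose $c$ small, and then $\kappa=c\theta/4$. The right side is at most $CN^{-c'}\mathsf w$ for
some $c'>0$. Now take square roots in \eqref{eq:L2}. We obtain
\[
\E\sup_I\|w\|\le\E\|w(\tau)\|+C\eta^{1/2}+C\big(N_0^{d/2}T_0^{1/2}+N_0^{-c'}\big)\mathsf w .
\]
Choosing $N_0$ large and then $T_0$ small proves \eqref{eq:goal}.
\end{proof}

\section{Existence of a global solution}\label{sec:global}

\subsection{The truncated equation and its energy}
Let $\vartheta$ be a smooth function on $[0,\infty)$ with $0\le\vartheta'\le1$, equal to $x$ for
$x\le1$ and constant for $x\ge2$. Put $\vartheta_n(x)=n\vartheta(x/n)$ and
$F_n(z)=\vartheta_n(|z|)^\alpha z$. Then $F_n$ is of class $C^1$ and has a bounded derivative.
Moreover $|F_n'(z)|\le C|z|^\alpha$ uniformly in $n$. Define
\[
\cE_n(u)=\frac12\|\nabla u\|^2+\Psi_n(u),\qquad
\Psi_n(u)=\int_M\int_0^{|u(x)|}\vartheta_n(y)^\alpha y\,dy\,dx .
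\]
We have $\cE_n\le\cE$, where $\cE(u)=\frac12\|\nabla u\|^2+\frac1{\alpha+2}\int_M|u|^{\alpha+2}dx$.

\begin{lemma}\label{lem:energy}
Let $u_0\in H^1$. Equation \eqref{eq:lin} with $G=-iF_n(u)$ and $u(0)=u_0$ has a global solution
$u_n$ which is continuous in $H^1$. It satisfies $\|u_n(t)\|=\|u_0\|$ and, for all $k\ge1$,
\[
\E\sup_{[0,T]}\cE_n(u_n)^k\le C_{k,T}\,\cE(u_0)^k .
\]
\end{lemma}

\begin{proof}
The map $F_n$ is Lipschitz on $L^2$ and has linear growth on $H^1$. By Lemma \ref{lem:H1}, the
Picard iterates converge in $C([0,T];L^2)$ and are bounded in $L^2(\Omega;C([0,T];H^1))$. Their
limit is a solution. By the same lemma it is continuous in $H^1$ and preserves the mass.

Apply It\^o's formula to $\Psi_n(e^{\eta\Delta}u_n)$ and let $\eta\to0$. This is legitimate by
dominated convergence, since $F_n'$ is bounded and continuous. With $u=u_n$, we find
\begin{multline*}
d\Psi_n(u)=\Re\langle F_n(u),i\Delta u\rangle dt+\sum_\lambda\Re\langle F_n(u),A_\lambda u\rangle dW_\lambda\\
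+\frac12\sum_\lambda\Re\big(\langle F_n(u),A_\lambda^2u\rangle+\langle A_\lambda F_n(u),A_\lambda u\rangle\big)dt .
\end{multline*}
Both sums vanish because $\dv\xi_\lambda=0$. The first term cancels the contribution of $G$ to
$\frac12d\|\nabla u\|^2$ in \eqref{eq:H1}. Hence
\[
d\cE_n(u)=\frac12\sum_\lambda\langle C_\lambda u,u\rangle dW_\lambda
+\frac14\sum_\lambda\langle C_\lambda'u,u\rangle dt .
\]
By \eqref{eq:C}, the drift and the diffusion coefficient are bounded by $C\cE_n(u)$. The
Burkholder and Gronwall inequalities conclude the proof.
\end{proof}

\subsection{A priori Strichartz bounds}

\begin{lemma}\label{lem:tight}
For every $T$, we have $\PP(|u_n|_T>R)\to0$ as $R\to\infty$. The convergence is uniform in $n$
and for $u_0$ in a bounded set of $H^1$.
\end{lemma}

\begin{proof}
The first two terms of $|u_n|_T$ have bounded moments, by Lemma \ref{lem:energy}, the equation and
Kolmogorov's criterion. For the third we may work on one time interval of length $1$. We may also
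stop $u=u_n$ when its $H^1$ norm reaches a given number $R_0$. Constants may depend on $R_0$ but
not on $n$. Let $I$ be a subinterval whose ends are stopping times. Proposition \ref{prop:full}
with $s=1$ and $G_2=0$ shows that $\E\|u\|_{\sigma,r}$ is finite for each $n$.

Given $N$, define $\Theta$ by $\Theta^\alpha=N^{(1-\sigma)/2}$. Using a smooth cutoff, write
$F_n=F^\flat+F^\sharp$, with $F^\flat=0$ for $|z|\ge2\Theta$ and $F^\sharp=0$ for $|z|\le\Theta$.
Then $F^\flat$ has Lipschitz constant $C\Theta^\alpha$, and
\[
|F^\sharp(z)-F^\sharp(z')|\le C\Theta^{\alpha-\beta}(|z|+|z'|)^\beta|z-z'| .
\]
By \eqref{eq:besov} and H\"older's inequality,
\[
\|Q_NF^\flat(u)\|_{L^1(I;L^2)}\le CN^{\delta-1}\Theta^\alpha,\qquad
\|Q_NF^\sharp(u)\|_{r'}\le CN^{\delta-\sigma}\Theta^{\alpha-\beta}\|u\|_m^\beta\|u\|_{\sigma,r}.
\]
Apply Proposition \ref{prop:full} with $s=1$ and $\delta$ small. Multiply by $N^\sigma$ and sum
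over $N$. This gives
\[
\E\|u\|_{\sigma,r}\le C_1+C_1\E\big(\|u\|_m^\beta\|u\|_{\sigma,r}\big).
\]
Choose $\eta_0$ with $C_1\eta_0^\beta=\frac12$. Cut the stopped interval into successive intervals
$I_1,I_2,\dots$, each of which ends when $\|u\|_m$ reaches $\eta_0$ on it. Call $I_j$ complete if
this value is reached. The intervals after the first incomplete one are trivial. Let $Z_j$ be the
norm $\|u\|_{\sigma,r}$ on $I_j$. Then $\E Z_j\le2C_1$ for every $j$.

If $I_j$ is complete, H\"older's inequality and \eqref{eq:GN} give $\eta_0\le
C|I_j|^{1/m-1/m_1}Z_j^{r/m_1}$. That is, $Z_j\ge c|I_j|^{-\kappa}$ for a fixed $\kappa>0$. The
total length is at most $1$. So, if $I_1,\dots,I_J$ are complete, Jensen's inequality gives
$\sum_{j\le J}Z_j\ge cJ^{1+\kappa}$. This event has probability $O(J^{-\kappa})$. Outside it, the
norm on the whole interval is at most $\sum_{j\le J}Z_j$. The probability that this norm exceeds
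$R$ is therefore $O(J^{-\kappa}+J/R)$.
\end{proof}

\subsection{The global solution}
We now prove our second main result.

\begin{theorem}\label{thm:global}
Let $M$ be a compact riemannian manifold of dimension $d\ge3$, let the noise satisfy Assumption
\ref{ass:noise}, and let $0<\alpha<\frac4{d-2}$. For every $u_0\in H^1(M)$, equation
\eqref{eq:NLS} has a global solution $u$ in the sense of Definition \ref{def:sol}, and this
solution is pathwise unique. It satisfies
\[
\|u(t)\|=\|u_0\|,\qquad\E\sup_{[0,T]}\cE(u)^k\le C_{k,T}\,\cE(u_0)^k\quad(k\ge1).
\]
Moreover, given $T,\eps>0$ and a bounded subset of $H^1$, there is $C$ such that any two solutions
with data $u_0,v_0$ in this set satisfy
\[
\PP\Big(\sup_{[0,T]}\|u-v\|>C\|u_0-v_0\|\Big)\le\eps .
\]
If $d=3$, the paths of $u$ are strongly continuous in $H^1$.
\end{theorem}

\begin{proof}
Let $n'\ge n$ and let $R$ be large. Put $\rho=T\wedge\inf\{t:|u_n|_t+|u_{n'}|_t>R\}$. We apply
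Proposition \ref{prop:stab} to $u_n$ and $u_{n'}$, with
\[
H=i(F-F_n)(u_n)-i(F-F_{n'})(u_{n'}).
\]
We have $|F(z)-F_n(z)|\le n^{\alpha-\beta}|z|^{\beta+1}$. So \eqref{eq:GN} gives $\|H\|_{r'}\le
C_Rn^{\alpha-\beta}$ on $[0,\rho]$. Hence $\E\sup_{[0,\rho]}\|u_n-u_{n'}\|\to0$ as $n\to\infty$.
By Lemma \ref{lem:tight}, $\PP(\rho<T)$ is uniformly small for large $R$. Thus $u_n$ converges in
probability in $C([0,T];L^2)$, for every $T$, to an adapted process $u$.

Along a subsequence the convergence is almost sure. By lower semicontinuity and Fatou's lemma, $u$
inherits the bounds of Lemmas \ref{lem:energy} and \ref{lem:tight}. This holds for every $\sigma$
close to $1$, so $u$ has the regularity required in Definition \ref{def:sol}. Since
$\alpha+1<\frac{2d}{d-2}$, the functions $F_n(u_n)$ converge to $F(u)$ in $L^1([0,T]\times M)$, in
probability. The linear terms converge in $H^{-2}$. Therefore $u$ solves \eqref{eq:NLS}.

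Now let $u$ and $v$ be two solutions. Apply Proposition \ref{prop:stab} with $\eta=0$ and
$\rho=T\wedge\inf\{t:|u|_t+|v|_t>R\}$. Almost surely, $\rho=T$ for large $R$. This proves
uniqueness. By Lemma \ref{lem:tight}, we can choose $R$ such that $\PP(\rho<T)\le\eps/2$ for all
data in the given set. Markov's inequality then gives the Lipschitz bound.

Finally let $d=3$, so that $r=10/3$. By Bernstein's inequality, almost surely $P_Nu$ is
$O(N^{9/10-\sigma})$ in $L^r(0,T;L^\infty)$ and $O(N^{1/2})$ in $L^\infty(0,T;L^\infty)$.
Interpolating and taking $\sigma$ close to $1$, we get $u\in L^a(0,T;L^\infty)$ for every $a<4$.
Hence $F(u)\in L^1(0,T;H^1)$, and Lemma \ref{lem:H1}(i) shows that $u$ is continuous in $H^1$.
\end{proof}

\end{document}
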